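\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\allowdisplaybreaks

\title{Uniqueness of weak solutions to the generalized KdV and Benjamin--Ono equations at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $\partial_tu-|D|^\alpha\partial_xu\pm\partial_x(u^p)=0$ on the real line for $1\le\alpha\le2$. For $p\ge5$, we prove that a distributional solution which is continuous in the scaling-critical Sobolev space is determined by its initial value, provided only that $u^p$ is integrable in space-time. In particular, solutions of the mass-critical generalized KdV equation are unique in $C_tL^2_x\cap L^5_{t,x}$. For every $p\ge4$ we obtain unconditional well-posedness in $H^s$ for $s\ge\frac12-\frac1p$, which is the whole range where the nonlinearity is defined on $H^s$. The proof also covers the modified Benjamin--Ono equation in $L^\infty_tH^{1/2}_x$, and it justifies the inviscid limit in the energy space for data of any size.
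\end{abstract}

\tableofcontents

\section{Introduction}

We study uniqueness of real-valued solutions to
\begin{equation}\label{eq}
\partial_tu-|D|^\alpha\partial_xu+\mu\,\partial_x(u^p)=0\quad\text{in }(0,T)\times\R,\qquad u(0)=u_0,
\end{equation}
where $1\le\alpha\le2$, $p\ge3$ is an integer and $\mu=\pm1$. This is the generalized Korteweg--de Vries equation (gKdV) for $\alpha=2$ and the generalized Benjamin--Ono equation for $\alpha=1$. The case $(\alpha,p)=(1,3)$ is the modified Benjamin--Ono equation (mBO). The scaling-critical Sobolev exponent is $s_c=\frac12-\frac{\alpha}{p-1}$.

For $p\ge5$, local well-posedness in $H^{s_c}$ is due to Kenig, Ponce and Vega \cite{KPV93} when $\alpha=2$, to Vento \cite{V} when $\alpha=1$ (after \cite{MR,BP}), and to Campos, Linares and Santos \cite{CLS} for intermediate $\alpha$. For $p=3$ it holds in $H^s$ with $s\ge\frac{3-\alpha}4$ (\cite{KPV93,KT,G}). For $p=4$ we refer to \cite{KPV93,CLS,V}; the last of these treats $\alpha=1$ and $s>\frac13$. In these results the solution is unique only among functions obeying additional dispersive bounds, such as local smoothing, maximal function or Fourier restriction norm estimates.

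Following Kato \cite{K95}, uniqueness in the whole class $C_tH^s$ is called \emph{unconditional}. For \eqref{eq} the question can be posed exactly when $H^s\subset L^p_{\rm loc}$, that is, when $s\ge\frac12-\frac1p$. For a quadratic nonlinearity this limiting exponent has been reached for KdV in \cite{Z} and for $\frac{55}{38}<\alpha\le2$ in \cite{MZ}. For the modified KdV equation on $\R$, unconditional uniqueness was proved for $s>\frac14$ in \cite{KOY}. For general powers, the best results we know of are those of Molinet and Tanaka \cite{MT}. They allow analytic nonlinearities, but all lie in the range $s>\frac12$. In the other direction, Gismondi, Ma, Pathak and Radu \cite{GMPR} constructed non-unique solutions of periodic gKdV, in a generalized sense, just below $H^{\frac12-\frac1p}$. They conjectured that $\frac12-\frac1p$ is the threshold for unconditional well-posedness on the torus.

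Our starting point is the work of Kishimoto \cite{Ki25}, who proved uniqueness in $L^\infty_tH^{1/2}$ for the derivative nonlinear Schr\"odinger equation. Two further goals are named there. One is to descend to the exponent where the nonlinearity ceases to be defined. The other is to treat the energy space and the inviscid limit for mBO, where complete integrability is not available. On the line, we reach the first goal for \eqref{eq} with any $p\ge4$, and we also reach the second. For $p\ge5$ we go further, down to the scaling exponent.

Put
\[
s_*:=\frac{3-\alpha}{4}\quad(p=3),\qquad s_*:=\frac14\quad(p=4),\qquad s_*:=s_c\quad(p\ge5).
\]
We write $L^q_TX=L^q(0,T;X)$, $C_TX=C([0,T];X)$ and $L^q_{T,x}=L^q((0,T)\times\R)$. By a \emph{solution} we mean a function $u\in L^\infty_TH^{s_*}\cap L^p_{T,x}$ that satisfies the equation in the sense of distributions. Then $\partial_tu\in L^1_TH^{-3}$. Hence a solution in $L^\infty_TH^s$ has a representative which is weakly continuous in $H^s$ and continuous in $H^{s'}$ for all $s'<s$. We always use this representative.

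\begin{thm}\label{thm:main}
Let $1\le\alpha\le2$, $p\ge3$ and $\mu=\pm1$.
\begin{enumerate}
\item[\rm(i)] For any $T>0$, the problem \eqref{eq} has at most one solution in $C_TH^{s_*}\cap L^p_{T,x}$. If $p=3$, it has at most one solution in $L^\infty_TH^{s_*}$.
\item[\rm(ii)] Let $s\ge s_*$. Every point of $H^s(\R)$ has a neighborhood $U$, and a time $T>0$, such that \eqref{eq} has a solution in $C_TH^s\cap L^p_{T,x}$ for all $u_0\in U$. The solution depends continuously on $u_0$ in this space.
\end{enumerate}
\end{thm}

The condition $u\in L^p_{T,x}$ is automatic when $s\ge\frac12-\frac1p$, so we obtain the following.

\begin{cor}\label{cor:uu}
The problem \eqref{eq} is unconditionally locally well-posed in $H^s(\R)$ for
\[
s\ge\tfrac12-\tfrac1p\quad\text{if }p\ge4,\qquad\qquad s\ge\tfrac{3-\alpha}4\quad\text{if }p=3.
\]
In these ranges uniqueness holds even in $L^\infty_TH^s$, except possibly when $(p,s)=(4,\frac14)$.
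\end{cor}

In particular, solutions are always unique in the energy class $L^\infty_TH^{\alpha/2}$. This has the following consequence.

\begin{cor}\label{cor:inv}
Let $u\in C_TH^{\alpha/2}$ solve \eqref{eq}. For small $\varepsilon>0$, the solution of
\begin{equation}\label{eq:visc}
\partial_tu^\varepsilon-|D|^\alpha\partial_xu^\varepsilon+\mu\,\partial_x\big((u^\varepsilon)^p\big)=\varepsilon\partial_x^2u^\varepsilon,\qquad u^\varepsilon(0)=u_0,
\end{equation}
exists on $[0,T]$, and $u^\varepsilon\to u$ in $C_TH^{\alpha/2}$ as $\varepsilon\downarrow0$.
\end{cor}

\begin{rem}
(i) The assumption $u\in L^p_{T,x}$ says only that the nonlinearity $u^p$ is integrable. It is much weaker than a scale-invariant space-time bound. For $(\alpha,p)=(2,5)$, for example, the scale-invariant Lebesgue space is $L^8_{t,x}$, whereas Theorem~\ref{thm:main} gives uniqueness in $C_TL^2\cap L^5_{T,x}$.

(ii) The range in Corollary~\ref{cor:uu} is optimal for $p\ge4$. We do not claim optimality for $p=3$. The proof uses that waves with different velocities separate, and it does not apply to the torus.
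\end{rem}

Let us explain the proof. The main task is to show that an arbitrary solution obeys the Strichartz and bilinear estimates of a free wave, with no loss of derivatives. The usual tool for rough solutions is a refined Strichartz estimate, obtained on time intervals whose length is a fixed power of the frequency (\cite{KoTz,MT,Ki25}). Summing over these intervals loses derivatives, which cannot be afforded at the critical regularity. We instead treat the number $\nu_N$ of intervals needed up to frequency $N$ as the unknown, and we bound it in two stages.

In the first stage we prove $\nu_N\lesssim N^\beta$ for some $\beta<\frac32$. Initially the nonlinearity is only in $L^1_{t,x}$. We use a Strichartz estimate which accepts such a forcing term and weights it by the size of the solution at the same instant (Lemma~\ref{lem:str}). The weight allows us to use the square summability of the frequency pieces at each fixed time, and an absorption argument then yields a power gain. An absorption argument for an $L^1_x$ nonlinearity at the critical regularity, based on different estimates, was used by Luo and Zheng \cite{LZ} for the cubic NLS in $\dot H^{1/2}(\R^3)$.

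In the second stage we estimate each frequency interaction on a partition of the time interval adapted to the solution. On each piece all relevant norms are bounded, so an estimate of degree $p+1$ becomes \emph{linear} in the number of pieces. The outcome is
\[
\nu_N\le\epsilon\Big(1+\sum_{M\ge N}(N/M)^{\beta_*}\nu_M\Big),\qquad\beta<\beta_*<\tfrac32,
\]
with $\epsilon$ small. Together with the first stage, this forces $\sup_N\nu_N\le1$. Neither a gauge transformation nor a normal form is needed.

Several ingredients are borrowed. The derivation of bilinear estimates from local conservation laws is due to Planchon and Vega \cite{PV} and was developed by Ifrim and Tataru \cite{IT}. Tu and Zhou \cite{TZ} used it to reprove the local theory for mBO and modified KdV. The passage from smoothing estimates to Strichartz estimates through the Christ--Kiselev lemma follows \cite{BP}. Partitions adapted to a forcing term appear in \cite{Tat}, frequency envelopes are taken from \cite{Tao}, and the deduction of the inviscid limit from uniqueness follows the idea of Molinet \cite{M13}.

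Section~\ref{sec:pre} contains the linear and bilinear estimates. In Section~\ref{sec:setup} we classify and estimate the frequency interactions. The two stages occupy Sections~\ref{sec:I} and~\ref{sec:II}, and Theorem~\ref{thm:main} is proved in Subsection~\ref{subsec:proof}. Corollary~\ref{cor:inv} is proved in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

\begin{itemize}
\item Implicit constants may always depend on $\alpha$ and $p$. We write $\|\cdot\|_r$ for the norm of $L^r_x(\R)$.
\item From now on $s:=s_*$ and $a:=\frac12-s$. Then $s\ge0$, $0\le a\le\frac\alpha{p-1}$, and
\begin{equation}\label{exps}
a\le\tfrac14\le s\quad(p=3,4),\qquad\qquad(p-1)a=\alpha\quad(p\ge5).
\end{equation}
We have $s=0$ only for $(\alpha,p)=(2,5)$.
\item We put $\omega(\xi):=\xi|\xi|^\alpha$, $L:=\partial_t-i\omega(D)$ and $S(t):=e^{it\omega(D)}$. The equation is $Lu=-\mu\partial_x(u^p)$.
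\item Let $\lambda:=1+\delta$, where $0<\delta\le\frac1{100}$ is an absolute constant fixed in Lemma~\ref{lem:bil}. The letters $K,M,N$ range over $\{1,\lambda,\lambda^2,\dots\}$. Let $\chi$ be smooth, even, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-\lambda,\lambda]$. Put $P_1:=\chi(D)$ and $P_N:=\chi(D/N)-\chi(\lambda D/N)$ for $N>1$.
\item Let $Q_1:=\frac12P_1$, $Q_N:=\one_{(0,\infty)}(D)P_N$ for $N>1$, and $f_N:=Q_Nf$. For real $f$ we have $P_Nf=2\Re f_N$. The spectrum of $f_N$ lies in the interval $\Gamma_N$, where $\Gamma_1:=[-\lambda,\lambda]$ and $\Gamma_N:=[N/\lambda,\lambda N]$ for $N>1$.
\item For a solution $u$ we put $e_N(t):=N^s\|u_N(t)\|_2$. Thus $\sum_Ne_N(t)^2\sim\|u(t)\|_{H^s}^2$ and $\|u_N(t)\|_\infty\lesssim N^ae_N(t)$.
\end{itemize}

If $u$ is a solution, then $u_N\in W^{1,1}(0,T;L^2)$. The series $\sum_KP_Ku$ converges to $u$ in $L^p_{T,x}$, and in $L^p_x$ for a.e.\ $t$. Hence the cubical partial sums of
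\[
Q_N(u^p)=\sum_{N_1,\dots,N_p}Q_N(P_{N_1}u\cdots P_{N_p}u)
\]
converge in $L^1_TL^r$, and in $L^r_x$ for a.e.\ $t$, for every $r\ge1$. The same holds for products of two solutions. This justifies all the termwise estimates below.

\subsection{A weighted Strichartz estimate}

For $f$ with spectrum in $\Gamma_N$ and $0<|t|\le1$, we have the standard estimates (see \cite{KPV91})
\begin{equation}\label{disp}
\|S(t)f\|_\infty\lesssim(N^{\alpha-1}|t|)^{-\frac12}\|f\|_1,\qquad\|S(t)f\|_{L^4(0,1;L^\infty)}\lesssim N^{-\frac{\alpha-1}4}\|f\|_2 .
\end{equation}
For $N=1$ they follow from Bernstein's inequality. They hold for all $f$ if $S(t)$ is composed with a smooth frequency cutoff $\tilde Q_N$ adapted to $\Gamma_N$ and equal to $1$ there.

\begin{lem}\label{lem:str}
Let $1\le r\le2$, $q:=5-\frac2r$ and $T\le1$. If $v\in W^{1,1}(0,T;L^2)$ has spectrum in $\Gamma_N$, then
\[
\|v\|_{L^q_TL^\infty}^q\lesssim_rN^{-\frac{q(\alpha-1)}4}\|v(0)\|_2^q+N^{1-\alpha}\int_0^T\|v(t)\|_2^{q-1}\|Lv(t)\|_r\,dt .
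\]
\end{lem}

\begin{proof}
We first show that, for $f,F$ with spectrum in $\Gamma_N$,
\begin{equation}\label{free}
\int_0^1\|S(t)f\|_\infty^{q-1}\|S(t)F\|_\infty\,dt\lesssim_r N^{1-\alpha}\|f\|_2^{q-1}\|F\|_r .
\end{equation}
By \eqref{disp}, the sublinear map $F\mapsto\|S(\cdot)\tilde Q_NF\|_\infty$ is of weak type $(1,2)$ and of strong type $(2,4)$. For $1<r\le2$, Marcinkiewicz interpolation shows that it maps $L^r(\R)$ to $L^{2r}(0,1)$ with norm $\lesssim_rN^{-(\alpha-1)/(2r)}$. Since $\frac{q-1}4+\frac1{2r}=1$, H\"older's inequality gives \eqref{free}.

For $r=1$ we have $q=3$, and by \eqref{disp} it suffices to prove
\[
\int_0^1t^{-\frac12}\|S(t)f\|_\infty^2\,dt\lesssim N^{-\frac{\alpha-1}2}\|f\|_2^2 .
\]
By the $TT^*$ argument and \eqref{disp}, this follows from the boundedness on $L^2(0,\infty)$ of the operator with kernel $t^{-1/4}|t-\tau|^{-1/2}\tau^{-1/4}$. Schur's test with the function $t^{-1/2}$ applies, since $\int_0^\infty|1-y|^{-1/2}y^{-3/4}dy<\infty$.

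The map $\tau\mapsto S(t-\tau)v(\tau)$ is absolutely continuous in $L^\infty_x$, with derivative $S(t-\tau)Lv(\tau)$. Therefore
\[
\|v(t)\|_\infty^q\le\|S(t)v(0)\|_\infty^q+q\int_0^t\|S(t-\tau)v(\tau)\|_\infty^{q-1}\|S(t-\tau)Lv(\tau)\|_\infty\,d\tau .
\]
We integrate in $t$ and apply \eqref{disp} and \eqref{free}.
\end{proof}

\subsection{A bilinear estimate}

\begin{defn}\label{def:wave}
Fix $C_0\ge0$. An \emph{$N$-wave} on a compact interval $J$ is a function $v\in W^{1,1}(J;L^2)$ with spectrum in $\Gamma_N$, together with real functions $V_v$ and $G_v$ such that
\begin{equation}\label{wave}
2\Re(\bar v\,Lv)=\partial_x(V_v|v|^2)+G_v,\qquad\|V_v\|_{L^\infty}\le\delta N^\alpha+C_0,\qquad G_v\in L^1(J\times\R).
\end{equation}
We put
\[
\cB(v;J)^2:=\|v\|_{L^\infty(J;L^2)}^2+\|G_v\|_{L^1(J\times\R)},\qquad
\cX(v;J):=\cB(v;J)+N^{\frac{\alpha-1}4}\|v\|_{L^4(J;L^\infty)} .
\]
\end{defn}

Spatial translates of a wave are waves with the same $\cB$ and $\cX$. Since $\frac d{dt}\|v\|_2^2=\int G_v\,dx$, we have
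\begin{equation}\label{mass}
\cB(v;J)^2\le\|v(t_0)\|_2^2+2\|G_v\|_{L^1(J\times\R)}\qquad(t_0\in J).
\end{equation}

\begin{lem}\label{lem:bil}
If $\delta$ is small enough, there is $T_0(C_0)\in(0,1]$ with the following property. Let $|J|\le T_0(C_0)$, and let $v$ be an $N$-wave and $w$ a $K$-wave on $J$, with $K\le\frac45N$. Then
\[
N^\alpha\|vw\|_{L^2(J\times\R)}^2\lesssim\|v\|_{L^\infty L^2}^2\|w\|_{L^\infty L^2}^2+\int_J\big(\|G_v\|_1\|w\|_2^2+\|v\|_2^2\|G_w\|_1\big)dt .
\]
The implicit constant does not depend on $C_0$. The right-hand side is at most $\cB(v;J)^2\cB(w;J)^2$.
\end{lem}

\begin{proof}
On $\Gamma_N$ we can write $\omega'(\xi)=\omega'(N)+\int k_N(y)e^{i\xi y}dy$, where
\[
\|k_N\|_1\le C\delta N^\alpha\quad(N>1),\qquad\|k_1\|_1\le C,
\]
and $C$ is absolute. Indeed, let $\varphi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$. For $N>1$, the function $z\mapsto\big(\omega'(N+\delta Nz)-\omega'(N)\big)\varphi(z)$ has $H^1$ norm at most $C\delta N^\alpha$. This bounds the $L^1$ norm of its Fourier transform, which is invariant under affine changes of $z$. For $N=1$ we use $(\omega'(\xi)-\omega'(1))\varphi(\xi/2)\in H^1$.

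For $\xi,\xi'\in\Gamma_N$ we have $\omega(\xi)-\omega(\xi')=(\xi-\xi')\int_0^1\omega'(\theta\xi+(1-\theta)\xi')d\theta$. Together with \eqref{wave}, this gives
\[
\partial_t|v|^2=\partial_x\big(\omega'(N)|v|^2+j_v\big)+G_v,
\]
where
\[
j_v(x):=V_v|v|^2+\int_0^1\!\!\int k_N(y)\,v(x+\theta y)\,\overline{v(x-(1-\theta)y)}\,dy\,d\theta .
\]
A similar identity holds for $w$. The densities belong to $W^{1,1}(J;L^1)$ and the fluxes to $L^1(J;W^{1,1})$. Hence $\mathcal M(t):=\iint_{x<y}|v(t,x)|^2|w(t,y)|^2dx\,dy$ is absolutely continuous, and
\begin{align*}
\mathcal M'={}&\big(\omega'(N)-\omega'(K)\big)\int|vw|^2+\int\big(j_v|w|^2-|v|^2j_w\big)\\
&+\iint_{x<y}\big(G_v(x)|w(y)|^2+|v(x)|^2G_w(y)\big).
\end{align*}
Here $\omega'(N)-\omega'(K)\ge\frac25N^\alpha$. Let $Y$ be the right-hand side in the statement, and let
\[
Z:=\sup_{y}\|v\,w(\cdot,\cdot+y)\|^2_{L^2(J\times\R)}.
\]
Bernstein's inequality gives $Z\lesssim|J|NY<\infty$. We integrate the identity for $\mathcal M'$ over $J$, with $w$ replaced by any of its translates. By Cauchy--Schwarz,
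\[
\tfrac25N^\alpha Z\le Y+C(\delta N^\alpha+1+C_0)Z,
\]
with $C$ absolute. Fix $\delta$ so that $C\delta\le\frac1{10}$. The lemma follows when $N$ exceeds a number depending on $C_0$. For the remaining $N$ it follows from $Z\lesssim|J|NY$, if $T_0(C_0)$ is small.
\end{proof}

\section{Regularity of weak solutions: Setup}\label{sec:setup}

\subsection{Classification of frequency interactions}

We consider tuples $\vec N=(N_0,N_1,\dots,N_p)$, where $N_0$ is the output frequency and the other entries are the inputs. Let $M_1\ge\dots\ge M_{p+1}$ be the decreasing rearrangement of $\vec N$, with ties broken by the order of the indices. The two indices carrying $M_1$ and $M_2$ are called \emph{leading}. We call $\vec N$ \emph{interacting} if there are $\xi_j\in\Gamma_{N_j}\cup(-\Gamma_{N_j})$ with $\xi_0+\dots+\xi_p=0$. Otherwise $Q_{N_0}(P_{N_1}f_1\cdots P_{N_p}f_p)$ always vanishes. Put $c_0:=\frac1{100p}$.

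\begin{lem}\label{lem:geom}
Let $\vec N$ be interacting.
\begin{enumerate}
\item[\rm(i)] $M_2\ge M_1/(2p)$.
\item[\rm(ii)] If $M_4\le c_0M_1$, then $M_3\le\frac45M_1$.
\item[\rm(iii)] If $p\ge4$, $M_1>2$ and $M_5>\frac45M_1$, then $p\ge5$ and $M_6>c_0M_1$.
\end{enumerate}
\end{lem}

\begin{proof}
If $M_1>1$, then $M_1/\lambda\le p\lambda M_2$, which gives (i). Next suppose that $n\in\{3,5\}$, $M_1>2$ and $M_n>\frac45M_1$. The frequencies belonging to $M_1,\dots,M_n$ have moduli in $[0.79M_1,1.01M_1]$. Since $n$ is odd, their sum has modulus at least $M_1/3$. It must be cancelled by the other frequencies, so $n\le p$ and $M_{n+1}>c_0M_1$. This proves (iii). It also proves (ii), whose hypothesis forces $M_1>2$.
\end{proof}

Thus each interacting tuple belongs to one of the following two classes. We attach a constant $\Lambda=\Lambda(\vec N)$ to each tuple in these classes.
\begin{center}
\renewcommand{\arraystretch}{1.6}
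\begin{tabular}{|c|l|l|}\hline
Class & Definition & $\Lambda$\\ \hline
\texttt{I} & $M_2\ge\frac{M_1}{2p}$, \ $M_3\le\frac45M_1$, \ $M_4\le c_0M_1$ & $M_1^{-\alpha}\prod_{j\ge5}M_j^{1/2}$\\ \hline
\texttt{II} & interacting, \ $M_4>c_0M_1$ & $M_1^{(1-\alpha)/2}$ \ if $p=3$\\
 & & $M_1^{1/2-\alpha}\prod_{j\ge6}M_j^{1/2}$ \ if $p\ge4$\\ \hline
\end{tabular}
\end{center}
All sums over $\vec N$ below run over these two classes.

\subsection{Multilinear estimates}

Let $J\subset[0,1]$ with $|J|\le T_0(C_0)$, and let $v_j$ be $N_j$-waves on $J$. We put $\cY_j:=\cX(v_j;J)$ if $\vec N$ is of class \texttt{II}, the index $j$ is not leading, and $N_j>c_0M_1$. In all other cases we put $\cY_j:=\cB(v_j;J)$.

\begin{lem}\label{lem:multi}
For $\vec N$ of class \texttt{I} or \texttt{II},
\begin{gather}
\|v_0v_1\cdots v_p\|_{L^1(J\times\R)}\lesssim\Lambda\prod_{j=0}^p\cY_j,\label{multi1}\\
N_0^{\frac{\alpha-1}4}\Big\|\int_0^tS(t-\tau)\,\partial_xQ_{N_0}\Big(\one_J\prod_{j=1}^p\Re v_j\Big)d\tau\Big\|_{L^4(0,1;L^\infty)}\lesssim N_0\Lambda\prod_{j=1}^p\cY_j.\label{multi2}
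\end{gather}
\end{lem}

\begin{proof}
We show that the indices split into two groups $\mathcal A$ and $\mathcal A'$, depending only on $\vec N$, with
\begin{equation}\label{split}
\Big\|\prod_{j\in\mathcal A}v_j\Big\|_{L^2(J\times\R)}\Big\|\prod_{j\in\mathcal A'}v_j\Big\|_{L^2(J\times\R)}\lesssim\Lambda\prod_{j=0}^p\cY_j .
\end{equation}
This implies \eqref{multi1}. For $M_1\le2$ it follows from Bernstein's inequality, so let $M_1>2$. Write $v^{(j)}$ for the wave at frequency $M_j$. Any factor not mentioned below is put in either group and estimated in $L^\infty_{t,x}$, at the cost of $M_j^{1/2}$.

In class \texttt{I}, we apply Lemma~\ref{lem:bil} to $v^{(1)}v^{(3)}$ and to $v^{(2)}v^{(4)}$. For the latter, note that $M_4\le M_2/50$.

In class \texttt{II} with $p=3$, we use the same pairs. We estimate $v^{(1)},v^{(2)}$ in $L^\infty L^2$ and $v^{(3)},v^{(4)}$ in $L^4L^\infty\subset L^2L^\infty$.

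In class \texttt{II} with $p\ge4$, we estimate $v^{(2)}v^{(3)}v^{(4)}$ by $L^\infty L^2\times L^4L^\infty\times L^4L^\infty$, which gives the factor $M_1^{(1-\alpha)/2}$. If $M_5\le\frac45M_1$, Lemma~\ref{lem:bil} gives the factor $M_1^{-\alpha/2}$ for $v^{(1)}v^{(5)}$. Otherwise $M_6>c_0M_1$ by Lemma~\ref{lem:geom}. We then estimate $v^{(1)}v^{(5)}v^{(6)}$ like the first triple, which gives $M_1^{(1-\alpha)/2}\sim M_1^{-\alpha/2}M_6^{1/2}$. This proves \eqref{split}.

For \eqref{multi2}, assume $0\in\mathcal A$. Let $F$ and $F'$ be the products of the functions $\one_J\Re v_j$ over $\mathcal A\setminus\{0\}$ and over $\mathcal A'$, respectively. For $\phi\in L^2$, the function $v_0=S(t)Q_{N_0}\phi$ is a wave with $V=G=0$ and $\cX(v_0;J)\lesssim\|\phi\|_2$. By \eqref{split}, the operator $\mathcal T:L^2_x\to L^2_{t,x}$, $\phi\mapsto F\,S(t)Q_{N_0}\phi$, satisfies
\[
\|\mathcal T\|\,\|F'\|_{L^2_{t,x}}\lesssim\Lambda\prod_{j\ge1}\cY_j .
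\]
By \eqref{disp}, the operator
\[
h\mapsto\int_0^1S(t-\tau)\partial_xQ_{N_0}(Fh)\,d\tau=S(t)\partial_x\mathcal T^*h
\]
maps $L^2_tL^2_x$ to $L^4_tL^\infty_x$ with norm $\lesssim N_0^{1-(\alpha-1)/4}\|\mathcal T\|$. The Christ--Kiselev lemma \cite{CK} states that a bound for an integral operator from $L^{q_1}_t$ to $L^{q_2}_t$ (with Banach space values) persists, up to a constant, when the integral is restricted to $\tau<t$, provided $q_1<q_2$. We apply it with $q_1=2$, $q_2=4$ and take $h=F'$.
\end{proof}

For the finitely many tuples with $M_1$ below a given bound, we shall use instead the trivial consequence of H\"older's and Bernstein's inequalities:
\begin{equation}\label{trivial}
\text{the left sides of \eqref{multi1}, \eqref{multi2} are at most }\ C(M_1)\,|J|\prod_j\|v_j\|_{L^\infty(J;L^2)} .
\end{equation}

Proposition~\ref{prop:gain} below provides a number $\beta\in(0,\frac32)$ depending only on $\alpha$ and $p$. Its proof does not use the rest of this section. We fix $\gamma>0$, sufficiently small in terms of $\alpha$ and $p$, such that
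\[
\beta_*:=\tfrac32-2\gamma>\beta .
\]
Define
\[
\kappa(\vec N):=N_0^{1+2s}\Lambda\prod_{j=0}^pN_j^{-s},\qquad\vartheta(\vec N):=\min\{1,M_3/N_0\}^\gamma .
\]
Note that $\vartheta\sim1$ in class \texttt{II}.

\begin{lem}\label{lem:sum}
Let $z^0,\dots,z^p$ be nonnegative sequences with $\ell^2$ norms at most $1$. For every $M$,
\begin{equation}\label{sum1}
\sum_{\vec N:\,M_1=M}\kappa\,(M/N_0)^{\beta_*+\gamma}\prod_{j=0}^pz^j_{N_j}\lesssim1 .
\end{equation}
Suppose in addition that $H\ge1$ and $\|\one_{K\ge H}z^j_K\|_{\ell^2}\le\epsilon$ for all but at most two indices $j$. Then
\begin{equation}\label{sum2}
\sum_{\vec N:\,M_1=M}\kappa\,\vartheta\,(M/N_0)^{\beta_*}\prod_{j=0}^pz^j_{N_j}\lesssim\epsilon+(H/M)^\gamma .
\end{equation}
\end{lem}

\begin{proof}
In class \texttt{II} with $p=3$, all frequencies are comparable and $\kappa\sim M^{1-2s+(1-\alpha)/2}=1$. These tuples contribute $O(1)$ to \eqref{sum1}. In the other cases $\kappa\sim(N_0/M_1)^{1+2s}\kappa'$, where
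\[
\kappa'=M_1^{1-\alpha}(M_3M_4)^{-s}\prod_{j\ge5}M_j^a\quad(\texttt{I}),\qquad
\kappa'=M_1^{\frac32-\alpha-2s}M_5^{-s}\prod_{j\ge6}M_j^a\quad(\texttt{II}).
\]
In class \texttt{II} with $p=4$ we have $1+2s=\frac32$ and $\kappa'\le M_5^{-1/4}$, which is summable. For the remaining cases we claim that
\begin{equation}\label{kappa}
\kappa\lesssim(N_0/M_1)^{\frac32-\gamma}(M_{p+1}/M_k)^\gamma,\qquad\text{with $k=3$ in class \texttt{I} and $k=5$ in class \texttt{II}.}
\end{equation}
In class \texttt{I} with $p\le4$, \eqref{exps} gives $1+2s\ge\frac32$ and $\kappa'\le M_3^{-1/4}$, which suffices. Let $p\ge5$ and $d:=\frac12-2s$. Using $(p-1)a=\alpha$ we find
\begin{align*}
\kappa'&=\Big(\frac{M_4}{M_1}\Big)^{\alpha-1}\Big(\frac{M_4}{M_3}\Big)^s\prod_{j\ge5}\Big(\frac{M_j}{M_4}\Big)^a&&(\texttt{I}),\\
\kappa'&=\Big(\frac{M_5}{M_1}\Big)^{\alpha-1-d}\prod_{j\ge6}\Big(\frac{M_j}{M_5}\Big)^a&&(\texttt{II}).
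\end{align*}
We have $d\le a$, and $d=2a-\frac12\le\frac{\alpha-1}2$. If $d\le0$, then $s\ge\frac14$ and $\kappa'\le(M_{p+1}/M_k)^{\min\{s,a\}}$, which gives \eqref{kappa}. If $d>0$, then
\[
\kappa'\le(M_{p+1}/M_1)^d\le(N_0/M_1)^{d-\gamma}(M_{p+1}/M_k)^\gamma,
\]
and \eqref{kappa} follows because $1+2s+d=\frac32$.

Given $M_1$, there are $O(1)$ choices for $M_2,\dots,M_{k-1}$ and for the order of the indices. Given $M_k$ and $M_{p+1}$, there are $O\big((1+\log(M_k/M_{p+1}))^p\big)$ choices for the frequencies in between. Since $k<p+1$, the frequencies $M_k$ and $M_{p+1}$ carry two of the $\ell^2$ sequences. Schur's test now gives \eqref{sum1}.

To prove \eqref{sum2}, first consider the tuples with $M_3<H$. There $\vartheta\,(N_0/M)^\gamma\le(H/M)^\gamma$, and we apply \eqref{sum1}. If $M_3\ge H$, at least three indices have $N_j\ge H$, and one of them is not exceptional. We apply \eqref{sum1} with its sequence restricted to $K\ge H$.
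\end{proof}

\subsection{Equations for the localized mass densities}

Let $u,\tilde u$ be solutions and $w:=u-\tilde u$. For given $N$, put $u^{\rm lo}:=\sum_{K\le c_0N}P_Ku$, define $\tilde u^{\rm lo}$ likewise, and set
\[
V_{u_N}:=-\mu p\,(u^{\rm lo})^{p-1},\qquad V_{w_N}:=-\mu\sum_{l=1}^p(u^{\rm lo})^{l-1}(\tilde u^{\rm lo})^{p-l}.
\]
We define $G_{u_N},G_{w_N}\in L^1_{T,x}$ by the identity in \eqref{wave}. For functions $f^0,\dots,f^p$ we write
\[
[f^0,\dots,f^p]_{\vec N,J}:=\sup_{y_0,\dots,y_p}\Big\|\prod_{j=0}^pf^j_{N_j}(t,x+y_j)\Big\|_{L^1(J\times\R)} .
\]

\begin{lem}\label{lem:source}
For every interval $J\subset[0,T]$,
\begin{align}
\|G_{u_N}\|_{L^1(J\times\R)}&\lesssim\sum_{\vec N:\,N_0=N}\min\{N,M_3\}\,[u,\dots,u]_{\vec N,J},\label{srcu}\\
\|G_{w_N}\|_{L^1(J\times\R)}&\lesssim\sum_{l=1}^p\ \sum_{\vec N:\,N_0=N}D_l\,[w,u,\dots,u,w,\tilde u,\dots,\tilde u]_{\vec N,J}.\label{srcw}
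\end{align}
In \eqref{srcw}, $w$ occupies the positions $0$ and $l$. We set $D_l:=N$ if $N_l\le M_3$, and $D_l:=\min\{N,M_3\}$ otherwise.
\end{lem}

\begin{proof}
Let $W$ be a product of $p-1$ factors $u^{\rm lo}$ or $\tilde u^{\rm lo}$, and let $f$ be $u$ or $w$. Since $W$ is real,
\begin{equation}\label{comm}
2\Re\big(\bar f_N\,\partial_xQ_N(Wf)\big)=\partial_x(W|f_N|^2)-W_x|f_N|^2+2\Re\big(\bar f_N[\partial_xQ_N,W]f\big).
\end{equation}
If $q_N$ is the kernel of $Q_N$, then $\|yq_N'\|_1\lesssim1$ and
\[
[\partial_xQ_N,W]f(x)=-\int_0^1\!\!\int yq_N'(y)\,W_x(x-\theta y)f(x-y)\,dy\,d\theta .
\]
Only the pieces $P_Kf$ with $N/2\le K\le2N$ contribute to this commutator. We expand $W$ into frequency pieces. On a piece of frequency $K$, the derivative acts as convolution with a kernel of $L^1$ norm $O(K)$. Hence the last two terms of \eqref{comm} are bounded in $L^1$ by a sum over tuples of class \texttt{I}, each with the factor $M_3\le c_0N$.

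In $Lu_N=-\mu\partial_xQ_N(u^p)$, the terms with exactly one input above $c_0N$ add up to $\partial_xQ_N(V_{u_N}u)$, and we apply \eqref{comm}. The terms with no such input vanish. In all other terms $M_3>c_0N$, so the derivative costs $N\lesssim\min\{N,M_3\}$. This proves \eqref{srcu}.

For \eqref{srcw}, write $u^p-\tilde u^p=\sum_lu^{l-1}w\,\tilde u^{p-l}$. In the $l$-th summand we apply \eqref{comm} to the terms with $N_j\le c_0N$ for all $j\ne0,l$. In each remaining term $N_j>c_0N$ for some $j\ne0,l$. If $N_l>M_3$, then $l$ is leading, and so $M_3\ge\min\{N_0,N_j\}>c_0N$. Thus $N\lesssim D_l$ for all the remaining terms.
\end{proof}

\section{Regularity of weak solutions: I. A power gain}\label{sec:I}

From now on, \emph{solutions are assumed to belong to $C_TH^s$ when $p\ge5$.} In this section $T\le T_0(0)$, and constants may depend on the solution. Sums over $\vec K$ run over $K_1\ge\dots\ge K_p$. We put
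\[
\Sigma_N^r:=\sum_{\vec K:\,K_1\ge N/(2p)}\|u_{K_1}\cdots u_{K_p}\|_{L^1_TL^r}.
\]
By Lemma~\ref{lem:geom}(i), $\|Q_N(u^p)\|_{L^1_TL^r}\lesssim\Sigma^r_N$.

\begin{prop}\label{prop:gain}
There are $r\in[1,2]$ and $\beta\in(0,\frac32)$, depending only on $\alpha$ and $p$, such that every solution satisfies
\[
N^{\frac12+\frac1r+s}\,\Sigma_N^r\lesssim_uN^\beta .
\]
\end{prop}

\subsection{The cubic and quartic equations}

Let $p\le4$. Suppose that $\|Q_N(u^p)\|_{L^1_{T,x}}\lesssim N^{-g}$ for some $g\in[0,\frac17]$; this is true for $g=0$. Since $s\ge\frac14$, Lemma~\ref{lem:str} with $r=1$ gives
\[
\|u_K\|_{L^3_TL^\infty}^3\lesssim1+K^{2-\alpha-2s-g}\lesssim K^{\frac12-g}.
\]
We estimate $u_{K_1}$ in $L^\infty L^2$, $u_{K_2}$ by Bernstein's inequality, and the one or two remaining factors in $L^3L^\infty$. For $1\le r\le2$ this yields
\[
\|u_{K_1}\cdots u_{K_p}\|_{L^1_TL^r}\lesssim K_1^{-s}K_2^{\frac34-\frac1r+\frac{1-2g}3}.
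\]
For $g=0$ and $r=1$, the right-hand side is at most $K_1^{-1/6}$. Hence $\Sigma^1_N\lesssim N^{-1/7}$, and we may take $g=\frac17$. With $r=\frac{84}{83}$ the exponent of $K_2$ then vanishes, so $\Sigma_N^r\lesssim N^{-s}\log^p(2N)$. This proves Proposition~\ref{prop:gain} for $p\le4$, with any $\beta\in(\frac12+\frac{83}{84},\frac32)$.

\subsection{The critical case}

\begin{lem}\label{lem:absorb}
Let $p\ge5$, and let $u$ be a solution with $u^p\in L^1_TL^r$. Assume that either
\[
s>0,\quad1\le r\le2,\quad0<g<s,\qquad\text{or}\qquad s=0,\quad r=1,\quad g=\tfrac1{12}.
\]
Then $\Sigma_N^r\lesssim_uN^{-g}$.
\end{lem}

\begin{proof}
Let $A\ge1$. No implicit constant in this proof depends on $A$. Put
\[
h_N:=\min\{N,A\}^g,\qquad\Phi(t):=\sup_Nh_N\|Q_N(u^p)(t)\|_r,\qquad\zeta_K:=K^{-\frac14}+\int_0^Te_K(t)^2\Phi(t)\,dt .
\]
Since $h_N$ is bounded, $\Phi\in L^1(0,T)$. Summing $e_K(t)^2$ at fixed time gives
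\begin{equation}\label{zeta}
\sum_K\zeta_K\lesssim1+\|\Phi\|_{L^1}.
\end{equation}
Let $q=5-\frac2r\in[3,4]$. Lemma~\ref{lem:str} gives
\begin{equation}\label{Lq}
\|u_K\|_{L^q_TL^\infty}^q\lesssim K^{2-\alpha-(q-1)s}h_K^{-1}\zeta_K .
\end{equation}
Here the contribution of the initial value is covered by the term $K^{-1/4}$ in $\zeta_K$, because $g+\frac14\le\frac34\le2-\alpha+\frac{q(\alpha-1)}4$.

Let $\rho_K:=\sup_te_K(t)$. The orbit of $u$ is compact in $H^s$, so $\rho_K\to0$. We claim that, for some $\epsilon>0$,
\begin{equation}\label{claim}
h_{K_1}\|u_{K_1}\cdots u_{K_p}\|_{L^1_TL^r}\lesssim\rho_{K_1}^\epsilon\Big(\frac{K_p}{K_1}\Big)^\epsilon\sum_{j=1}^p\zeta_{K_j}.
\end{equation}
Assume this for the moment, and let $Y$ be the sum of the left-hand sides over all $\vec K$. Expanding $u^p$ at fixed time shows that $\|\Phi\|_{L^1}\lesssim Y$. The terms of $Y$ with $K_1<K_*$ are bounded by Bernstein's inequality, and the others by \eqref{claim} and \eqref{zeta}. Thus
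\[
\|\Phi\|_{L^1}\lesssim Y\le C(K_*)+C\sup_{K\ge K_*}\rho_K^\epsilon\,\big(1+\|\Phi\|_{L^1}\big).
\]
We take $K_*$ large and absorb $\|\Phi\|_{L^1}$, which is finite. This bounds $Y$ uniformly in $A$. Letting $A\to\infty$ gives $\sum_{\vec K}K_1^g\|u_{K_1}\cdots u_{K_p}\|_{L^1_TL^r}<\infty$, which implies the lemma.

\medskip\noindent\emph{Proof of \eqref{claim} for $s>0$.}
Since $\frac1r=\frac12+\frac{4-q}2$, we have at each time
\[
\|u_{K_1}\cdots u_{K_p}\|_r\le\|u_{K_1}\|_2\,\|u_{K_2}\|_2^{4-q}\,\|u_{K_2}\|_\infty^{q-3}\prod_{j\ge3}\|u_{K_j}\|_\infty .
\]
We estimate the $L^\infty_x$ norms of $u_{K_2},\dots,u_{K_5}$ in $L^q_t$; their powers add up to $q$. All other norms are estimated in $L^\infty_t$. Define $b$ by $qb=2-\alpha-(q-1)s-g$. By \eqref{Lq} and the inequality $h_{K_1}/h_K\le(K_1/K)^g$ for $K\le K_1$, the left side of \eqref{claim} is
\[
\lesssim\rho_{K_1}K_1^{g-s}\,K_2^{-(4-q)s+(q-3)b}\,(K_3K_4K_5)^b\prod_{j\ge6}K_j^a\ \sum_j\zeta_{K_j}.
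\]
We have $-s\le b\le a$, since $q(b+s)=2-\alpha+s-g\ge0$ and $qb\le1-2s=2a$. Hence the exponents of $K_2,\dots,K_p$ form a nondecreasing sequence. By \eqref{exps}, their sum is
\[
-(4-q)s+qb+(p-5)a=s-g .
\]
Since $K_j$ is nonincreasing in $j$, Chebyshev's sum inequality allows us to replace each of these exponents by their mean. The total power of the frequencies is therefore at most $\prod_{j\ge2}(K_j/K_1)^{(s-g)/(p-1)}$. This proves \eqref{claim}.

\medskip\noindent\emph{Proof of \eqref{claim} for $s=0$.}
Now $\alpha=2$, $p=5$ and $q=3$. By \eqref{Lq},
\begin{equation}\label{L5}
\|u_K\|_{L^5_{T,x}}^5\le\rho_K^2\|u_K\|_{L^3_TL^\infty}^3\lesssim\rho_K^2h_K^{-1}\zeta_K .
\end{equation}
In this step only, we regard $u_N$ as a wave with $V=0$ and $G=2\Re(\bar u_NLu_N)$. Then $\|G(t)\|_1\lesssim N^{3/2}h_N^{-1}\Phi(t)$. For $K\le\frac45N$, Lemma~\ref{lem:bil} gives
\[
\|u_Nu_K\|_{L^2_{T,x}}^2\lesssim N^{-2}+N^{-\frac12}h_K^{-1}(\zeta_N+\zeta_K)\lesssim N^{-\frac12}h_K^{-1}(\zeta_N+\zeta_K).
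\]
Since $\|u_K\|_\infty\lesssim K^{1/2}$, it follows that
\begin{equation}\label{off}
\iint|u_N|^2|u_K|^3\,dx\,dt\lesssim(K/N)^{\frac12}h_K^{-1}(\zeta_N+\zeta_K).
\end{equation}
By \eqref{L5}, this also holds for $\frac45N<K\le N$. We write
\[
|u_{K_1}\cdots u_{K_5}|=\big(|u_{K_1}|^2|u_{K_5}|^3\big)^{\frac13}\,|u_{K_1}|^{\frac13}\,|u_{K_2}u_{K_3}u_{K_4}|
\]
and use H\"older's inequality with exponents $3,15,5,5,5$. By \eqref{L5} and \eqref{off},
\[
\|u_{K_1}\cdots u_{K_5}\|_{L^1_{T,x}}\lesssim\rho_{K_1}^{\frac2{15}}(K_5/K_1)^{\frac16}h_{K_5}^{-1}\sum_j\zeta_{K_j}.
\]
As $h_{K_1}/h_{K_5}\le(K_1/K_5)^{1/12}$, this proves \eqref{claim}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gain} for $p\ge5$]
If $s=0$, Lemma~\ref{lem:absorb} gives the result with $r=1$ and $\beta=\frac32-\frac1{12}$. Let $s>0$. The lemma with $r=1$ gives $\|Q_N(u^p)\|_{L^1_{T,x}}\lesssim N^{-3s/4}$. By Bernstein's inequality, $u^p\in L^1_TL^r$ for $\frac1r=1-\frac s2$. We apply the lemma again, with this $r$ and $g=\frac34s$, and obtain $\beta=\frac32-\frac s4$.
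\end{proof}

\section{Regularity of weak solutions: II. Removing the loss}\label{sec:II}

We consider solutions on $[0,T]$ such that
\begin{equation}\label{H}
\sup_t\sum_Ke_K(t)^2\le R^2,\qquad\sup_t\sum_{K\ge H}e_K(t)^2\le\eta^2 .
\end{equation}
The parameters are chosen in the following order. First $R$ is given, and $\eta\in(0,1)$ is small in terms of $R$. Then $H\ge1$ is arbitrary, and we fix $M_*\ge H/c_0$ with $(H/M_*)^\gamma\le\eta$. Finally $T$ is small in terms of $R,\eta,H$. Unless indicated otherwise, implicit constants may depend on $R$, but not on $\eta,H,T$ or the solution.

By \eqref{H}, $\|u^{\rm lo}\|_\infty\lesssim H^{1/2}+\eta N^{\alpha/(p-1)}$. For small $\eta$, the bound on $V$ in \eqref{wave} therefore holds with $C_0=C_0(R,H)$. So $u_N$ is an $N$-wave, and so is $w_N$ when $\tilde u$ also satisfies \eqref{H}. We assume $T\le\min\{T_0(0),T_0(C_0)\}$.

\subsection{A self-improving estimate}

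Define absolutely continuous measures on $[0,T]$ by
\[
b_K(J):=K^{2s}\|G_{u_K}\|_{L^1(J\times\R)},\qquad\sigma_K(J):=K^{4s+\alpha-1}\|u_K\|_{L^4(J;L^\infty)}^4,
\]
and
\[
\nu_N:=\sum_{K\le N}\big(\eta^{-2}b_K+\eta^{-1}\sigma_K\big),\qquad\bar\nu_N:=\sum_{M\ge N}(N/M)^{\beta_*}\nu_M .
\]
If $\nu$ is a finite measure without atoms, any interval $I$ can be divided into at most $1+\nu(I)$ intervals of $\nu$-measure at most $1$.

\begin{prop}\label{prop:key}
Assume \eqref{H}, with the parameters chosen as above. Then $\nu_N([0,T])\le1$ for all $N$.
\end{prop}

\begin{proof}
\emph{Step 1: a rough bound.}
Let $r$ be as in Proposition~\ref{prop:gain}. The case $q=4$ of Lemma~\ref{lem:str} and Bernstein's inequality give
\[
\sigma_N([0,T])\lesssim1+N^{1+s}\|Q_N(u^p)\|_{L^1_TL^2}\lesssim1+N^{\frac12+\frac1r+s}\Sigma_N^r .
\]
The function $V_{u_N}|u_N|^2$ has spectrum in $\{|\xi|\lesssim N\}$, so
\[
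b_N([0,T])\lesssim N^{1+2s}\|u_N\|_{L^\infty_TL^{r'}}\big(\|Q_N(u^p)\|_{L^1_TL^r}+\|V_{u_N}u_N\|_{L^1_TL^r}\big)\lesssim N^{\frac12+\frac1r+s}\Sigma^r_N .
\]
By Proposition~\ref{prop:gain},
\begin{equation}\label{rough}
\nu_N([0,T])\lesssim_{u,\eta}N^\beta .
\end{equation}
Since $\beta<\beta_*$, each $\bar\nu_N$ is a finite measure.

\medskip\noindent\emph{Step 2: estimates on a good interval.}
Call $J$ \emph{$M'$-good} if $\nu_{M'}(J)\le1$. For such $J$, put $x_K:=K^s\cB(u_K;J)$. For $M_*\le M\le M'$ put
\[
\tilde x_M:=\Big(\sum_{M/(2p)\le K\le M}x_K^2\Big)^{\frac12},\qquad z^{(M)}_K:=\one_{K\le M}\big(x_K+\one_{K>c_0M}\,\sigma_K(J)^{\frac14}\big).
\]
By \eqref{mass}, $x_K^2\le e_K(t_0)^2+2b_K(J)$ for a fixed $t_0\in J$. Together with \eqref{H}, this gives
\begin{equation}\label{good}
\sum_{M_*\le M\le M'}\tilde x_M^2\lesssim\eta^2,\qquad\|z^{(M)}\|_{\ell^2}\lesssim1,\qquad\|\one_{K\ge H}z_K^{(M)}\|_{\ell^2}\lesssim\eta^{\frac14}.
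\end{equation}

Fix $K\le M$, and consider the tuples with $N_0=K$ and $M_1=M$. We apply Lemma~\ref{lem:multi} to translates of the waves $u_{N_j}$. For the two leading indices, $N_j^s\cY_j=x_{N_j}$ with $M/(2p)\le N_j\le M$. For the others, $N_j^s\cY_j\le z^{(M)}_{N_j}$. Also $\min\{K,M_3\}\le K\vartheta$. We group the tuples according to their leading indices, and treat these as the exceptional indices in \eqref{sum2}. This yields
\begin{equation}\label{locb}
K^{2s}\sum_{N_0=K,\ M_1=M}\min\{K,M_3\}\,[u,\dots,u]_{\vec N,J}\lesssim\eta^{\frac14}(K/M)^{\beta_*}\tilde x_M^2 .
\end{equation}
Let $F_{K,M}$ be the sum of $\partial_xQ_K(P_{N_1}u\cdots P_{N_p}u)$ over the same tuples. At least one leading index is an input. Hence \eqref{multi2}, and \eqref{sum1} with $z^0=\one_{\{K\}}$, give
\begin{equation}\label{locs}
K^{s+\frac{\alpha-1}4}\Big\|\int_0^tS(t-\tau)\one_JF_{K,M}\,d\tau\Big\|_{L^4_TL^\infty}\lesssim(K/M)^{\beta_*}\tilde x_M .
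\end{equation}

\medskip\noindent\emph{Step 3: if $\bar\nu_N(I)\le1$, then $\nu_N(I)\lesssim\eta^{1/4}$.}
Such an interval $I$ is $N$-good. Below, $\tilde x_M$ refers to $I$. For $M_*\le M\le N$ we use Step 2 on $I$ itself. For $M>N$ with $M\ge M_*$, we divide $I$ into at most $1+\nu_M(I)$ intervals that are $M$-good. On each of them the quantity $\tilde x_M$ is $O(\eta)$. The tuples with $M_1<M_*$ are estimated by \eqref{trivial}. From \eqref{srcu} and \eqref{locb} we obtain
\[
\sum_{K\le N}b_K(I)\lesssim C(M_*)T+\eta^{\frac14}\sum_{M_*\le M\le N}\tilde x_M^2+\eta^{\frac94}\sum_{M>N}\Big(\frac NM\Big)^{\beta_*}\big(1+\nu_M(I)\big)\lesssim\eta^{\frac94},
\]
provided $T$ is small.

Let $t_0$ be the left endpoint of $I$. For $M_*\le K\le N$, Duhamel's formula from $t_0$ and \eqref{locs} give in the same way
\[
\sigma_K(I)^{\frac14}\lesssim e_K(t_0)+\sum_{K\le M\le N}(K/M)^{\beta_*}\tilde x_M+\eta\,(K/N)^{\beta_*}.
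\]
By \eqref{H} and \eqref{good}, the right side has $\ell^2$ norm $O(\eta)$ in this range of $K$. For $K<M_*$, Bernstein's inequality gives $\sigma_K(I)\lesssim C(M_*)T$. Hence $\sum_{K\le N}\sigma_K(I)\lesssim\eta^4$ for small $T$. Altogether $\nu_N(I)\lesssim\eta^{1/4}+\eta^3$.

\medskip\noindent\emph{Step 4: conclusion.}
We divide $[0,T]$ according to $\bar\nu_N$ and apply Step 3 on each piece. This gives
\begin{equation}\label{linear}
\nu_N([0,T])\le C\eta^{\frac14}\Big(1+\sum_{M\ge N}(N/M)^{\beta_*}\nu_M([0,T])\Big).
\end{equation}
For $A\ge1$ let $Y_A:=\sup_N\nu_N([0,T])\max\{1,N/A\}^{-\beta}$, which is finite by \eqref{rough}. Since $\beta<\beta_*$, \eqref{linear} implies $Y_A\le C'\eta^{1/4}(1+Y_A)$, with $C'$ independent of $A$. For small $\eta$ we get $Y_A\le1$. We then let $A\to\infty$.
\end{proof}

The constant in \eqref{rough} was used only to ensure finiteness. So $\eta$ and $T$ depend on the solution only through $R$ and $H$. We now know that \eqref{good} holds for $J=[0,T]$ and all $M\ge M_*$. In particular,
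\begin{equation}\label{lossless}
\cX(u_N;[0,T])\lesssim N^{-s}.
\end{equation}

\subsection{Difference and envelope estimates}

Put $s':=s-2\gamma$.

\begin{prop}\label{prop:diff}
Let $m\ge1$, and let $\eta$ be small in terms of $R$ and $m$. Let $u,\tilde u$ be solutions satisfying \eqref{H}, with $T$ small in terms of $R,m,\eta,H$.
\begin{enumerate}
\item[\rm(i)] The difference $w=u-\tilde u$ satisfies
\[
\sup_NN^{s'}\|w_N\|_{L^\infty_TL^2}\le2\sup_NN^{s'}\|w_N(0)\|_2 .
\]
\item[\rm(ii)] Let $d_N>0$ be such that $N^{s'}d_N$ is nonincreasing and $N^md_N$ is nondecreasing. If $\|u_N(0)\|_2\le d_N$ for all $N$, then $\|u_N\|_{L^\infty_TL^2}\le2d_N$ for all $N$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Put
\[
B:=\sup_NN^{s'}\cB(w_N;[0,T]),\qquad X:=\sup_NN^{s'}\cX(w_N;[0,T]).
\]
Let $z^{(M)}$ now denote the sum of the sequences in \eqref{good} for $u$ and for $\tilde u$, with $J=[0,T]$.

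We first check that $X<\infty$. Substitute $w=u-\tilde u$ in the right side of \eqref{srcw} and use $D_l\le N$. Then \eqref{multi1}, \eqref{trivial} and \eqref{sum1} give $N^{2s}\|G_{w_N}\|_{L^1_{T,x}}\lesssim1$. The other parts of $X$ are finite by \eqref{lossless}.

Next we apply \eqref{multi1} to \eqref{srcw} directly, using that the $w_K$ are waves. This gives
\[
N^{2s'}\|G_{w_N}\|_{L^1_{T,x}}\lesssim X^2\Big(C(M_*)T+\sum_{l=1}^p\ \sum_{N_0=N,\ M_1\ge M_*}\kappa\,\frac{D_l}N\Big(\frac{N_l}N\Big)^{2\gamma}\prod_{j\ne0,l}z^{(M_1)}_{N_j}\Big).
\]
We have
\begin{equation}\label{Dl}
\frac{D_l}N\Big(\frac{N_l}N\Big)^{2\gamma}\le\vartheta\,\Big(\frac{M_1}N\Big)^{2\gamma}\Big(\frac{N_l}{M_1}\Big)^\gamma .
\end{equation}
Indeed, if $N_l\le M_3$, then $(N_l/N)^\gamma\le\vartheta\,(M_1/N)^\gamma$, and otherwise $D_l/N\le\vartheta$. For fixed $M_1=M$ we use \eqref{sum2} with the exceptional sequences $z^0=\one_{\{N\}}$ and $z^l_K=\one_{K\le M}(K/M)^\gamma$. The remaining factor $(N/M)^{\beta_*-2\gamma}$ is summable over $M\ge N$. For small $T$, \eqref{mass} therefore gives
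\begin{equation}\label{B}
B^2\le\sup_NN^{2s'}\|w_N(0)\|_2^2+C\eta^{\frac14}X^2 .
\end{equation}

Now apply \eqref{multi2} in Duhamel's formula for $w_N$. The contribution of a tuple to $N^{s'+(\alpha-1)/4}\|w_N\|_{L^4_TL^\infty}$ is at most a constant times
\[
\kappa\,(N_l/N)^{2\gamma}\prod_{j\ne0,l}z^{(M_1)}_{N_j},
\]
multiplied by $B$ in class \texttt{I} and by $X$ in class \texttt{II}. We sum over class \texttt{I} by \eqref{sum1}. We sum over class \texttt{II}, where $\vartheta\sim1$, by \eqref{sum2}. The sequences $z^0,z^l$ are as before, and \eqref{trivial} handles $M_1<M_*$. The result is $X\lesssim B+\eta^{1/4}X$. Hence $X\lesssim B$, and (i) follows from \eqref{B}.

(ii) Replace $d_N$ by $d_N+\epsilon N^{-s'}$, which satisfies the same hypotheses. By \eqref{lossless}, the quantities
\[
B:=\sup_N\cB(u_N;[0,T])/d_N,\qquad X:=\sup_N\cX(u_N;[0,T])/d_N
\]
are then finite. In each tuple with $N_0=N$, let $l$ be the index of the largest input. Then $N_l\ge M_2\ge N/(2p)$, and so $d_{N_l}\lesssim_m(N/N_l)^{s'}d_N$. We estimate the factors with indices $0$ and $l$ in terms of $B$ or $X$, and the others by $z^{(M_1)}$. Using \eqref{srcu} in place of \eqref{srcw}, we arrive at the same sums as in (i), because $\min\{N,M_3\}\le D_l$. Thus
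\[
B^2\le1+C_m\eta^{\frac14}X^2,\qquad X\le C_m(B+\eta^{\frac14}X).
\]
It follows that $B\le2$. Finally let $\epsilon\to0$.
\end{proof}

\subsection{Proof of the main theorem}\label{subsec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Let $u,\tilde u\in C_TH^s\cap L^p_{T,x}$ be solutions with the same initial value. Choose $R$ from their norms, and then $\eta$. Both orbits are compact in $H^s$, so \eqref{H} holds on all of $[0,T]$ for some $H$. Proposition~\ref{prop:diff}(i) gives $u=\tilde u$ on an interval whose length depends only on $R,\eta,H$. Finitely many repetitions cover $[0,T]$.

Now let $p=3$ and $u,\tilde u\in L^\infty_TH^s$. For $\ell\ge1$, the function $\ell^{-\alpha/2}u(\ell^{-\alpha-1}t,\ell^{-1}x)$ is again a solution. This rescaling does not increase the $H^s$ norm, and it multiplies the $\dot H^s$ norm by at most $\ell^{-s}$. For large $\ell$, both rescaled solutions therefore satisfy \eqref{H} with $H=2$. We conclude as before.

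(ii) Let $s_1\ge s$ be the regularity of the data, and put $m:=s_1+3$. For $f\in H^{s_1}$ define
\[
d_N[f]:=N^{-s_1}\sup_K\min\{N/K,K/N\}^{2\gamma}K^{s_1}\|f_K\|_2 .
\]
Then $\|f_N\|_2\le d_N[f]$. If $f\ne0$, this sequence satisfies the hypotheses of Proposition~\ref{prop:diff}(ii). The map $f\mapsto(N^{s_1}d_N[f])_N$ is sublinear and bounded from $H^{s_1}$ to $\ell^2$, hence Lipschitz. Given a point of $H^{s_1}$, we can therefore choose successively $R,\eta,H$ and an open neighborhood $U$ such that
\[
16\sum_NN^{2s}d_N[f]^2\le R^2,\qquad16\sum_{N\ge H}N^{2s}d_N[f]^2\le\eta^2\qquad(f\in U).
\]
Let $T$ be the corresponding time in Proposition~\ref{prop:diff}.

Let $0\ne f\in U\cap H^\infty$. The classical energy method (see \cite{Sa,ABFS}) gives a maximal solution $u\in C([0,T^*);H^\infty)$, whose $H^2$ norm is unbounded if $T^*<\infty$. The function $\Theta(t):=\sup_N\|u_N(t)\|_2/d_N[f]$ is continuous, since $d_N[f]\ge d_1[f]N^{-m}$. Also $\Theta(0)\le1$. If $\Theta\le4$ on $[0,t]$ with $t\le T$, then \eqref{H} holds there, and Proposition~\ref{prop:diff}(ii) gives $\Theta\le2$. By continuity,
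\begin{equation}\label{env}
\|u_N(t)\|_2\le2d_N[f]
\end{equation}
for all $t\le T$ with $t<T^*$. Applying the same proposition with $d_N=C_fN^{-3}$ bounds the $H^2$ norm on this range. Hence $T^*>T$.

By \eqref{lossless},
\[
\|u_N\|_{L^6_{T,x}}^6\le\|u_N\|_{L^\infty_TL^2}^2\|u_N\|_{L^4_TL^\infty}^4\lesssim N^{1-\alpha-6s},
\]
and the exponent is negative. For $p<6$ we interpolate with $L^2_{T,x}$. For $p>6$ we use $\|u_N\|_\infty\lesssim N^a$ and get $\|u_N\|^p_{L^p_{T,x}}\lesssim N^{a-2}$. In all cases there is $\epsilon>0$ such that
\begin{equation}\label{Lp}
\|u_N\|_{L^p_{T,x}}\lesssim N^{-\epsilon}.
\end{equation}

Let $f_n\in U\cap H^\infty$ converge in $H^{s_1}$ to $f\in U$, and let $u^n$ be the corresponding solutions. By Proposition~\ref{prop:diff}(i), $(u^n_N)_n$ is Cauchy in $C_TL^2$ for each $N$. By \eqref{env} and \eqref{Lp}, the high frequencies of $u^n$ are uniformly small in $C_TH^{s_1}\cap L^p_{T,x}$. Thus $u^n$ converges in this space to a solution with initial value $f$. The limit satisfies \eqref{H}, \eqref{env} and \eqref{Lp}. The same argument therefore applies to any convergent sequence in $U$, and it proves continuous dependence.
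\end{proof}

\appendix
\section{The inviscid limit}\label{app}

We prove Corollary~\ref{cor:inv}. Put
\[
E(f):=\frac12\big\||D|^{\frac\alpha2}f\big\|_2^2-\frac\mu{p+1}\int f^{p+1}dx .
\]
Smooth solutions of \eqref{eq} conserve $E$ and the $L^2$ norm. By Theorem~\ref{thm:main}, $u$ is locally in time a limit of smooth solutions in $C_tH^{\alpha/2}$, so it conserves both quantities.

The product of $p$ functions in $H^{\alpha/2}$ lies in $H^{(\alpha-1)/2}$. The operator $e^{\varepsilon t\partial_x^2}S(t)\partial_x$ maps the latter space to $H^{\alpha/2}$ with norm $O_\varepsilon(t^{-3/4})$ for $t\le1$. By the contraction principle, \eqref{eq:visc} has a unique maximal solution that is continuous in $H^{\alpha/2}$. It is smooth for $t>0$, and it continues as long as its $H^{\alpha/2}$ norm stays bounded.

Let $R:=1+\|u\|_{L^\infty_TH^{\alpha/2}}$. Let $T_\varepsilon\le T$ be the largest time such that $\|u^\varepsilon\|_{H^{\alpha/2}}\le R$ on $[0,T_\varepsilon]$. The $L^2$ norm of $u^\varepsilon$ is nonincreasing, and
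\[
\frac d{dt}E(u^\varepsilon)=-\varepsilon\big\||D|^{\frac\alpha2}\partial_xu^\varepsilon\big\|_2^2+\varepsilon\mu p\int(u^\varepsilon)^{p-1}(\partial_xu^\varepsilon)^2dx .
\]
The last integral is bounded by $\|u^\varepsilon\|_{2p-2}^{p-1}\|\partial_xu^\varepsilon\|_4^2\le C_R\|u^\varepsilon\|_{H^{5/4}}^2$. Since $\frac54<1+\frac\alpha2$, interpolation gives
\begin{equation}\label{ineq}
\|u^\varepsilon(t)\|_2\le\|u_0\|_2,\qquad E(u^\varepsilon(t))\le E(u_0)+C_R\,\varepsilon t\qquad(0\le t\le T_\varepsilon).
\end{equation}

Let $\varepsilon_n\to0$ and $t_n\in[0,T_{\varepsilon_n}]$, with $t_n\to t_*$. The functions $t\mapsto u^{\varepsilon_n}(\min\{t,t_n\})$ are bounded in $H^{\alpha/2}$ and uniformly Lipschitz in $H^{-3}$. Along a subsequence they converge weakly in $H^{\alpha/2}$, uniformly in $t$. For each $t$, the convergence is then strong in $L^p_{\rm loc}$. The limit therefore solves \eqref{eq} on $[0,t_*]$ and is bounded in $H^{\alpha/2}$. By Corollary~\ref{cor:uu} it equals $u$ there. Hence $u^{\varepsilon_n}(t_n)\rightharpoonup u(t_*)$ in $H^{\alpha/2}$.

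The first inequality in \eqref{ineq} and conservation of the $L^2$ norm show that this convergence is strong in $L^2$. By interpolation it is strong in $L^{p+1}$. The second inequality and conservation of $E$ then give
\[
\limsup_n\big\||D|^{\frac\alpha2}u^{\varepsilon_n}(t_n)\big\|_2\le\big\||D|^{\frac\alpha2}u(t_*)\big\|_2,
\]
so the convergence is strong in $H^{\alpha/2}$. As the sequences were arbitrary, $\sup_{t\le T_\varepsilon}\|u^\varepsilon(t)-u(t)\|_{H^{\alpha/2}}\to0$. In particular $\|u^\varepsilon(T_\varepsilon)\|_{H^{\alpha/2}}<R$ for small $\varepsilon$, which forces $T_\varepsilon=T$. \qed

\end{document}
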